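\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\KHI}{\mathit{KHI}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\br}[1]{\langle #1\rangle}

\title{Sharp homology bounds for irreducible $\SL(2,\C)$ representations}
\author{Claude}
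\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a closed, oriented 3-manifold whose first homology has order less than $16$ admits an irreducible $\SL(2,\C)$ representation unless it is the connected sum of a lens space and some copies of $\RP^3$. For odd orders the same holds below $35$. Both bounds are sharp. We also find all odd prime powers $m$ for which some manifold with homology $\Z/m\Z$, other than a lens space, has no irreducible representation. The proofs combine instanton knot homology with a signed count of representations in the pillowcase.
\end{abstract}

\maketitle

\section{Introduction}

Representations into $\SL(2,\C)$ are a basic tool for studying 3-manifold groups. The characters of the reducible ones see only first homology, so one would like to know when irreducible ones exist. Call a closed, connected, oriented 3-manifold \emph{$\SL(2,\C)$-reducible} if its fundamental group has none. Zentner, and then Ghosh, Sivek, and Zentner, used gauge theory to show that this is rare when the homology is small.

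\begin{theorem}[\cite{zentner,gsz1}]
Let $Y$ be $\SL(2,\C)$-reducible. If $H_1(Y)$ is trivial, $(\Z/2\Z)^r$, or $(\Z/3\Z)^r$, then $Y$ is $S^3$, $\#^r\RP^3$, or $\pm L(3,1)$ respectively.
\end{theorem}

\begin{theorem}[\cite{gsz2}]
If $Y$ is $\SL(2,\C)$-reducible and $|H_1(Y)|<5$, then $Y$ is $S^3$, a lens space, or $\RP^3\#\RP^3$.
\end{theorem}

From now on $S^3$ counts as a lens space, and $S^1\times S^2$ does not. We call $Y$ \emph{standard} if it is the connected sum of a lens space and $k\geq0$ copies of $\RP^3$. Elements of order two map to the center of $\SL(2,\C)$, so standard manifolds are $\SL(2,\C)$-reducible. Our first two theorems say exactly how far the converse holds.

\begin{theorem}\label{thm:16}
If $|H_1(Y)|<16$, then there is an irreducible representation $\pi_1(Y)\to\SL(2,\C)$ unless $Y$ is standard. This fails for some $Y$ with $|H_1(Y)|=16$.
\end{theorem}

\begin{theorem}\label{thm:35}
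If $|H_1(Y)|$ is odd and less than $35$, then there is an irreducible representation $\pi_1(Y)\to\SL(2,\C)$ unless $Y$ is a lens space. This fails for some $Y$ with $|H_1(Y)|=35$.
\end{theorem}

The examples that show sharpness are known.

\begin{example}\label{ex:sharp}
(1) Consider the Seifert fibered space over $S^2(2,4,4)$ with group
\[ \langle u,v,w,h \mid h \text{ central},\ u^2h=v^4h=w^4h^{-1}=uvw=1\rangle \]
(compare \cite{sz-men}). It is aspherical and its homology has order $16$. An irreducible representation would send $h$ to $\pm1$. If $h\mapsto1$, then $u$ is sent to $\pm1$ and the image is abelian. If $h\mapsto-1$, then $u,v,uv$ have traces $0,\pm\sqrt2,\pm\sqrt2$, so $\tr[u,v]=2$ and the representation is reducible.

(2) A \emph{Motegi manifold} \cite{motegi} is the union of the exteriors of two nontrivial torus knots $T_{r,\pm s}$ and $T_{r',\pm s'}$, with the meridian of each glued to the Seifert fiber of the other. Its homology is cyclic of order $rsr's'\pm1$. Both signs occur, and the smallest order is $35$. If a representation is non-abelian on one side, then it sends the fiber of that side to the center. It is then central on the other side, hence on the first meridian, and hence everywhere, which is absurd. So it is abelian on both sides. It is then abelian if it is non-central on the torus, and central otherwise.
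\end{example}

For odd prime powers we need no bound on the order.

\begin{theorem}\label{thm:primes}
Let $m$ be an odd prime power, and let $Y$ be an $\SL(2,\C)$-reducible manifold with $H_1(Y)\cong\Z/m\Z$ that is not a lens space. Then $Y$ admits a degree-1 map onto a Motegi manifold with the same homology. Consequently such a $Y$ exists if and only if
\[ m=rsr's'\pm1,\qquad r,s,r',s'\geq2,\quad \gcd(r,s)=\gcd(r',s')=1. \]
\end{theorem}

The primes below $100$ of this form are $37$, $59$, $61$, $71$, $73$, $83$, and $89$. It was pointed out in \cite{gsz1} that Motegi's construction gives counterexamples from $37$ on. Theorem~\ref{thm:primes} says that it accounts for every prime at which there is a counterexample.

We do not prove that $Y$ in Theorem~\ref{thm:primes} is itself a Motegi manifold, and we do not determine all of the orders that occur when $m$ is not an odd prime power. Bascap\`e \cite{bascape} has classified the $\SU(2)$-abelian manifolds among unions of two Seifert pieces that each fiber over a disk with two singular fibers.

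\subsection{Strategy}

\subsubsection*{Reduction to a gluing problem}
As in \cite{zentner,gsz1,gsz2}, degree-1 maps reduce us to a toroidal manifold $M_1\cup M_2$. In the main case $H_1(M_i)\cong\Z$, and each $M_i$ becomes a lens space of order $p$ when filled along the longitude of the other. The lines on which a longitude has central holonomy cut the pillowcase into squares. Irreducible $\SU(2)$ representations of $\pi_1(M_1)$ cross some squares horizontally, those of $\pi_1(M_2)$ cross some vertically, and no square can be crossed in both ways.

\subsubsection*{Counting squares}
A square crossed by $M_2$ is a gap for $M_1$. We use the gap, together with the holonomy perturbation method of \cite{sz-pil,gsz2}, to show that the core of the lens space filling of $M_1$ has minimal instanton knot homology. This determines the Alexander polynomial of $M_1$. Herald's extension of the Casson invariant \cite{herald} then gives the signed number of times that each square is crossed.

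The main new step is an inequality for these numbers, Proposition~\ref{prop:half}. For odd $p$ it shows that $M_i$ crosses more than half of the squares unless it has the invariants of a torus knot. In the latter case $M_i$ is Seifert fibered by a theorem of Baker \cite{baker}, and the cyclic surgery theorem finishes the proof.

\subsection{Organization}
We describe the grid of squares in \S\ref{sec:pillow} and the reduction to toroidal manifolds in \S\ref{sec:decomp}. In \S\ref{sec:lens} we count the squares crossed by a manifold with a lens space filling. We rule out essential rational longitudes in \S\ref{sec:essential}, and we treat nullhomologous ones and prove the main theorems in \S\ref{sec:gluing}.

\section{A grid in the pillowcase}\label{sec:pillow}

A \emph{knot manifold} is a compact, connected, oriented, irreducible 3-manifold $M$ with $b_1(M)=1$ whose boundary is an incompressible torus. In this section its rational longitude $\lambda$ is nullhomologous. We fix a second slope $\lambda'$, at distance $p=\Delta(\lambda,\lambda')\geq1$.

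The pillowcase is the quotient of $\T=\operatorname{Hom}(H_1(\partial M),U(1))$ by $\iota(\xi)=\xi^{-1}$. The four fixed points of $\iota$ are called \emph{central}. We write $\xi(\gamma)=e^{\pi i\theta_\gamma}$ with $\theta_\gamma\in\R/2\Z$, and we put
\[ x=\theta_\lambda,\qquad y=\theta_{\lambda'}. \]
The \emph{vertical} lines $x\in\Z$ and the \emph{horizontal} lines $y\in\Z$ cut $\T$ into $4p$ \emph{squares}. The two circles $x=0$ and $y=0$ cut it into $p$ \emph{blocks} of four squares each.

Let $R(M)\subset\T$ be the set of $\xi$ for which $\operatorname{diag}(\xi,\xi^{-1})$ extends to an $\SU(2)$ representation of $\pi_1(M)$. The abelian representations give exactly the circle $x=0$. Suppose that $\operatorname{diag}(\chi,\chi^{-1})$ is a limit of irreducible representations. Then it is not central, and if it is non-central on $\partial M$ then $H^1(M;\C_{\chi^2})\neq0$ (compare \cite{klassen,hps}). Indeed, otherwise the abelian representations would account for the whole Zariski tangent space.

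Let $\tau$ and $\tau'$ be the translations of $\T$ by the characters of order two that are trivial on $\lambda$ and $\lambda'$ respectively. Twisting by a central character shows that $\tau$ preserves $R(M)$. If $p$ is even, then $\tau=\tau'$ permutes the blocks freely. If $p$ is odd, then $\tau$ adds $1$ to $y$ and $\tau'$ adds $1$ to $x$, and the torus $\bar\T=\T/\langle\tau,\tau'\rangle$ consists of $p$ squares.

\begin{lemma}\label{lem:nonvanishing}
If $M(\lambda')$ is standard, then $I^w_*(M(\lambda))\neq0$, where $w$ is dual to the core of the filling. In particular $R(M)$ meets $\{x=1\}$.
\end{lemma}

\begin{proof}
If $M(\lambda)$ is irreducible, this is \cite[Theorem~7.21]{km}. Suppose that $p\geq2$. By \cite[Theorem~2.0.3]{cgls}, applied to the boundary slope $\lambda$, one of the following holds: $M(\lambda)$ is Haken; $M(\lambda)$ is a sum of two lens spaces; $M(\lambda')$ contains a closed incompressible surface; or $M$ fibers with planar fiber. The second fails because $b_1(M(\lambda))=1$, and the third because $\pi_1(M(\lambda'))$ is virtually free. The fourth fails because the fiber would have connected boundary and so be a disk. Thus $M(\lambda)$ is irreducible.

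If $p=1$, then $M(\lambda)$ is zero-surgery on a nontrivial nullhomologous knot in a Heegaard Floer L-space, so it has no $S^1\times S^2$ summand \cite[Theorem~1.1]{hl}. It is therefore the sum of an irreducible manifold, whose $I^w_*$ is nonzero, and a rational homology sphere. For admissible bundles, $I^w_*$ is nonzero if and only if framed instanton homology is, by \cite[Theorem~1.3]{scaduto} and the nilpotence of $u^2-64$. Framed instanton homology obeys a K\"unneth formula and is nonzero for rational homology spheres \cite{scaduto}, so the lemma follows.
\end{proof}

\begin{lemma}\label{lem:path}
Suppose that $M(\lambda')$ is standard and that $R(M)$ meets the horizontal lines only where $x=0$. Then $R(M)$ contains a path from the left side of a block to its right side whose interior avoids $\{x=0\}$ and the horizontal lines.
\end{lemma}

\begin{proof}
The two central points with $x=1$ are not in $R(M)$. By Lemma~\ref{lem:nonvanishing} and \cite[Proposition~3.1]{gsz1}, the image of $R(M)$ in the pillowcase contains an embedded closed curve $C$ that is essential in the complement of these two points. Each component of $C\setminus\{x=0\}$ lifts to the interior of the upper or lower half of a block. If none of them ran from one vertical side to the other, we could push them all horizontally into the arc $\{x=0\}$, and $C$ would be inessential.
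\end{proof}

When $Y=M_1\cup M_2$ is a union of two such manifolds, we take $\lambda=\lambda_1$ and $\lambda'=\lambda_2$, and we write $R_i=R(M_i)$. Statements about $M_2$ have $x$ and $y$ exchanged, and $R_2$ is preserved by $\tau'$. Recall that $Y$ is \emph{$\SU(2)$-abelian} if all of its $\SU(2)$ representations have abelian image. In that case $R_1\cap R_2\subset\{x=y=0\}$.

\begin{proposition}\label{prop:grid}
Let $Y=M_1\cup M_2$ be $\SU(2)$-abelian, with $\lambda_1$ and $\lambda_2$ nullhomologous and with $M_1(\lambda_2)$ and $M_2(\lambda_1)$ standard. Assume that $p$ is odd, or that both fillings are lens spaces, or that $Y$ is $\SL(2,\C)$-reducible. Then:
\begin{enumerate}
\item both $M_i$ satisfy the hypotheses of Lemma~\ref{lem:path};
\item $p\geq4$;
\item if $H_1(M_1)\cong\Z$, then $M_1(\lambda_2)$ is a lens space.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $\rho$ be an $\SU(2)$ representation of $\pi_1(M_1)$ with $\rho(\lambda_1)\neq1$ and $\rho(\lambda_2)=\pm1$. It is irreducible, so $\rho(\lambda_2)=-1$. If $p$ is odd, we can change this sign by twisting, a contradiction. If $M_1(\lambda_2)$ is a lens space, then $\operatorname{ad}\rho$ has cyclic image, again a contradiction. So let $p$ be even and $Y$ be $\SL(2,\C)$-reducible.

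The group $\pi_1(M_1(\lambda_2))$ is a free product of finite cyclic groups. Hence $\rho$ factors through a product of finite abelian groups amalgamated over a central $\{\pm1\}$, with $\lambda_2$ mapping to $-1$. Conjugate each factor by a matrix in $\SL(2,\C[u])$ that is the identity at $u=1$ and diagonalizes the factor at $u=0$. Such matrices exist because $\SL(2,\C)$ is generated by elementary matrices. We get a polynomial family $\rho_u$ with $\rho_u(\lambda_2)=-1$, $\rho_1=\rho$, and $\rho_0$ abelian. Since $\tr\rho_u(\lambda_1)$ is nonconstant, so is the trace of a curve dual to $\lambda_2$, and the latter therefore takes every value. Thus every non-central point with $y=1$ extends to an $\SL(2,\C)$ representation of $\pi_1(M_1)$.

By Lemma~\ref{lem:nonvanishing} there is a point $\xi\in R_2$ with $y=1$. It comes from an irreducible representation, so it must be central, and it has $x=1$ because $M_2(\lambda_1)$ is standard. We may now repeat the argument with $M_1$ and $M_2$ exchanged, to find a central point of $R_1$ with $x=y=1$. This point is $\xi$ or $\tau\xi$, so $\xi\in R_1\cap R_2$, a contradiction.

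(2) Let $\eta_i\subset R_i$ be the paths given by Lemma~\ref{lem:path}, and suppose that $p\leq3$. If $p\leq2$, we can translate so that they cross the same block. If $p=3$, each crosses two of the three squares of $\bar\T$, so we can translate $\eta_1$ by a power of $\tau$ and $\eta_2$ by a power of $\tau'$ so that they cross the same square. In either case they meet at a point $\xi$ with $x=y=0$, which is an endpoint of both.

Hence there are representations $\rho_i$ of $\pi_1(M_i)$ over $\xi$ that are limits of irreducibles. They glue, so they are abelian, and neither is central. If $\xi$ is central, then conjugating one of them gives a non-abelian representation of $\pi_1(Y)$. Otherwise write $\rho_1=\operatorname{diag}(\chi,\chi^{-1})$, so that
\[ 0\neq H^1(M_1;\C_{\chi^2})\cong H^1(M_1(\lambda_2);\C_{\chi^2}). \]
But $\chi^2$ is trivial on every $\RP^3$ summand, so the last group is zero.

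(3) Otherwise $\pi_1(M_1(\lambda_2))=\langle u,v\mid u^2=v^k=1\rangle$ with $k\geq3$ odd. Send $u$ to a rotation by $\pi$, and send $v$ to a rotation by $2\pi/k$ about an axis that turns from the axis of $u$ to its negative. This path of $\SO(3)$ representations lifts to a path of $\SU(2)$ representations of $\pi_1(M_1)$, since $H^2(M_1;\Z/2\Z)=0$. By (1) the boundary values lie in a finite set, so they are constant. The two endpoints are abelian and are thus conjugate. But the trace of a lift of $uv$ equals $\pm2\sin(\pi/k)$ at one end and has the opposite sign at the other.
\end{proof}

\section{Minimal toroidal manifolds}\label{sec:decomp}

Call a rational homology sphere \emph{almost reducible} if it has no irreducible $\SL(2,\C)$ representation all of whose values are diagonalizable. This is weaker than being $\SL(2,\C)$-reducible. An almost reducible manifold is $\SU(2)$-abelian, and it is not hyperbolic \cite[Proposition~3.1.1]{cs}. Degree-1 maps are surjective on $\pi_1$, so both properties pass to their targets.

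A non-standard manifold is \emph{minimal} if every degree-1 map from it to a non-standard manifold is a homotopy equivalence. Rong proved that in any infinite sequence of degree-1 maps, all but finitely many are homotopy equivalences \cite[Theorem~3.9]{rong}. So every non-standard manifold maps with degree 1 onto a minimal one, whose first homology is a direct summand of the original.

Suppose that a rational homology sphere $Y=M_1\cup M_2$ is a union of knot manifolds. Let $T_i$ be the torsion subgroup of $H_1(M_i)$, let $o_i$ be the order of $\lambda_i$ in it, and let $p=\Delta(\lambda_1,\lambda_2)$. Duality and the Mayer--Vietoris sequence give
\begin{equation}\label{eq:order}
H_1(M_i,\partial M_i)\cong T_i,\qquad |H_1(Y)|=o_1o_2\,|T_1|\,|T_2|\,p.
\end{equation}
In particular $(o_1o_2)^2$ divides $|H_1(Y)|$.

\begin{lemma}\label{lem:minimal}
Let $Y$ be minimal and almost reducible, with $|H_1(Y)|$ odd or less than $16$. Then $Y=M_1\cup M_2$ is a union of knot manifolds. If $o_1=o_2=1$, then $M_1(\lambda_2)$ and $M_2(\lambda_1)$ are standard. If $|H_1(Y)|$ is odd, we can arrange that $T_1=0$ and that $M_1$ is hyperbolic or Seifert fibered.
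\end{lemma}

\begin{proof}
If $Y$ were a nontrivial connected sum, then its summands would be standard by minimality. At most one lens space summand can have order greater than $2$, because $Y$ is $\SU(2)$-abelian, so $Y$ would be standard. Hence $Y$ is irreducible.

By \cite[Theorem~1.2]{sz-men}, a non-standard, $\SU(2)$-abelian, Seifert fibered rational homology sphere either has base $S^2(2,4,4)$, or has base $S^2(3,3,3)$ and homology of even order. The order is then a multiple of $16$ or of $18$ respectively. So $Y$ is neither Seifert fibered nor hyperbolic, and by geometrization it contains an incompressible torus. If $o_2=1$, then pinching $M_2$ to a solid torus \cite[Proposition~4.2]{gsz1} gives a degree-1 map $Y\to M_1(\lambda_2)$. This map kills $\lambda_2$, so its target is standard. The same argument applies to $M_1$.

Finally, let $|H_1(Y)|$ be odd, and take two leaves of the JSJ tree. By \eqref{eq:order}, $\pi_1(Y)$ surjects onto the free product of the torsion subgroups of their first homology groups. If both were nontrivial there would be a non-abelian $\SU(2)$ representation. We let $M_1$ be a leaf with no torsion.
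\end{proof}

We will need the following mild sharpening of the results of \cite{zentner,gsz1}.

\begin{corollary}\label{cor:three}
An almost reducible manifold with $|H_1|\leq3$ is a lens space.
\end{corollary}

\begin{proof}
A minimal counterexample has $o_1=o_2=1$ and $p\leq3$ by \eqref{eq:order}. If $p=2$, then both fillings are $\RP^3$. This contradicts Proposition~\ref{prop:grid}(2).
\end{proof}

\section{Knot manifolds with lens space fillings}\label{sec:lens}

\begin{setup}\label{setup}
Let $M$ be a knot manifold with $H_1(M)\cong\Z$, and let $L=M(\lambda')$ be a lens space of order $p$, with core $K$. Let $g\geq1$ be the Seifert genus of $M$, let $\Delta_M$ be its symmetrized Alexander polynomial, and let $\sigma$ be its Levine--Tristram signature function. Put $a=\frac12\Delta_M''(1)$. The letter $\mu$ denotes a peripheral class with $\mu\cdot\lambda=1$.
\end{setup}

Write $L$ as an oriented quotient of $S^3\subset\C^2$, with the generator $[K]$ acting by $(\omega^c,\omega^d)$, where $\omega=e^{2\pi i/p}$. Let $L_0$ be the lens space obtained from $L$ by replacing $M$ with a solid torus whose meridian is $\lambda$. There $K$ is the core of a Heegaard solid torus, and it acts by some $(\omega,\omega^b)$. The self-linking number of $K$ is the same in $L$ and $L_0$, so
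\[ b\equiv cd\pmod p. \]
In $H_1(L)$ we have $[K]=\pm b\mu$, and the cores of the Heegaard solid tori represent $\pm c\mu$ and $\pm d\mu$. We can compute the Reidemeister torsion of $L$ either from $M$ or from the Heegaard splitting \cite{turaev}. This shows that for some sign and some $k$,
\begin{equation}\label{eq:torsion}
\Delta_M(t)=\pm t^k\,\frac{(t-1)(t^b-1)}{(t^c-1)(t^d-1)}\qquad\text{whenever } t^p=1\neq t.
\end{equation}

A \emph{root} is a point of $\{x=0\}$ with $\Delta_M(e^{2\pi i\theta_\mu})=0$. Let $\Gamma\subset R(M)$ consist of the roots and the boundary values of irreducible representations. It is compact, because abelian limits of irreducibles lie over roots. It misses the horizontal lines, by \eqref{eq:torsion} and because $\pi_1(L)$ is cyclic.

The strip $\{0<y<1\}$ is an annulus of $2p$ squares that embeds in the pillowcase, and $\tau'$ rotates it by half a turn. Let $\cA$ be its quotient by $\tau'$, an annulus of $p$ squares. For odd $p$ these are the squares of $\bar\T$. A square of $\cA$ is a \emph{gap} if it contains a path from its bottom to its top that avoids its vertical sides and the image of $\Gamma\cap\{0<y<1\}$.

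\subsection{Gaps and instanton knot homology}

Write $[k]=(t^{k/2}-t^{-k/2})/(t^{1/2}-t^{-1/2})$.

\begin{proposition}\label{prop:simple}
Suppose that $M$ has a gap. Then $\Delta_M\cdot[p]$ is a sum of $p$ monomials with coefficient $1$, whose exponents are distinct modulo $p$. Moreover $\Delta_M$ has degree $g$, and $a\geq2g-1$.
\end{proposition}

\begin{proof}
Lift the path in the gap to smooth embedded arcs $\eta$ and $\tau'\eta$ in the strip, which we take to be vertical near their ends. Let $\epsilon>0$ be small. Form a curve $C$ that follows $y=\epsilon$ from $\eta$ to $\tau'\eta$, climbs $\tau'\eta$, continues in the same direction along $y=1-\epsilon$ to $\eta$, and descends $\eta$. Since $\tau'$ exchanges the two regions between the arcs, $C$ bisects the area of the strip. We round its corners so that this remains true. Then $C$ misses $\Gamma$ and meets $\{x=0\}$ transversely in $p$ points. By Moser's argument, an area-preserving isotopy supported in the strip carries $\{y=\frac12\}$ to $C$.

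We claim that $\dim\KHI(L,K)\leq p$. For knots in $S^3$ the corresponding statement is \cite[Theorem~4.8]{sz-pil}. We recall the argument, to show that it applies to the slope $\lambda'$. Close up $M$ by gluing on $F\times S^1$, where $F$ is a once-punctured torus and $S^1$ is glued to $\lambda'$, and take the bundle dual to a nonseparating curve in $F$. The instanton homology of this closure has dimension $2\dim\KHI(L,K)$. The flat connections on $F\times S^1$ form a nondegenerate circle of irreducibles that double covers $\{y=\frac12\}$ \cite[\S7]{km}.

Area-preserving isotopies can be $C^1$-approximated by compositions of shears \cite{sz-pil}, and these are realized by holonomy perturbations in a collar of $\partial M$ \cite[\S4]{zentner}. So there is a perturbation whose critical points are the pairs of flat connections on $M$ and $F\times S^1$ that match along a curve $C^1$-close to $C$. There are $2p$ of them, all abelian on $M$. None lies over a root, so at each of them $H^1(M;\operatorname{ad}\rho)\cong\R$ is the tangent line to $\{x=0\}$. The restriction $H^0(M;\operatorname{ad}\rho)\to H^0(\partial M;\operatorname{ad}\rho)$ is onto. Transversality and the Mayer--Vietoris sequence now show that each critical point is nondegenerate, which proves the claim.

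The graded Euler characteristic of $\KHI(L,K)$ is $\Delta_M\cdot[p]$ up to a unit \cite[Theorem~1.6]{ly-euler}, and its extreme nonzero gradings differ by $2g+p-1$ \cite[Lemma~4.12]{ly-heeg}. The coefficients of $\Delta_M\cdot[p]$ in each residue class modulo $p$ add up to $1$. So the claim implies the assertions about monomials and degree.

Finally, the sum of the squares of the exponents of $\Delta_M\cdot[p]$ exceeds that of $[p]$ by $2pa$. Each exponent of $[p]$ is the smallest in absolute value in its residue class. The two extreme exponents $\pm(g+\frac{p-1}2)$ each contribute at least $p(2g-1)$ to the excess, so $a\geq2g-1$.
\end{proof}

\subsection{Crossing numbers}

Let $\lambda_C$ denote the Casson invariant.

\begin{theorem}[Herald \cite{herald-leg,herald}]\label{thm:herald}
Every neighborhood of $\Gamma$ in $\T$ contains an integral 1-chain $Z$, with $\iota_*Z=-Z$ and with boundary supported on the roots, such that
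\[ Z\cdot\{\theta_\mu=\alpha\}=-4\lambda_C(M(\mu))-\tfrac12\sigma(e^{2\pi i\alpha}) \]
for every choice of $\mu$ and every $\alpha$ with $\Delta_M(e^{2\pi i\alpha})\neq0$.
\end{theorem}

Here $Z$ comes from the irreducible part of a generically perturbed flat moduli space of $M$. The double cover of this 1-manifold is oriented and maps to $\T$, and we join the ends of its image to the nearby roots. All that we use about the sign conventions is that they are the same for every $M$.

Take $Z$ disjoint from the horizontal lines. For a square $Q$ of $\cA$, let $n(Q)$ be the total intersection number of $Z$ with upward vertical segments through the two lifts of $Q$ to the strip. Let $S$ be the set of squares with $n(Q)\neq0$.

\begin{lemma}\label{lem:n}
After a universal choice of sign, $\sum_Qn(Q)=4a$. The jump of $n$ across a vertical edge is, up to a universal sign, half the total change of $\sigma(e^{2\pi i\theta_\mu})$ along those of its lifts to the strip that lie in $\{x=0\}$. In particular $n$ does not depend on $Z$, and it vanishes on gaps.
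\end{lemma}

\begin{proof}
The difference of the circles $\{\theta_{\mu+\lambda}=\alpha\}$ and $\{\theta_\mu=\alpha\}$ is homologous to $\pm\{x=\frac12\}$ in the complement of the roots. So Theorem~\ref{thm:herald} and Casson's surgery formula give $Z\cdot\{x=\frac12\}=\pm4a$. The circle $\{x=\frac12\}$ passes through $p$ squares of the strip and $p$ squares outside it. The map $\iota$ carries the latter to the remaining squares of the strip, and it reverses both $Z$ and the upward direction. This proves the first claim.

The jump of $n$ counts the points of $\partial Z$ on the edge. The annulus between two circles $\{\theta_\mu=\alpha\}$ meets $\{x=0\}$ in a single segment, so Theorem~\ref{thm:herald} gives the second claim. These two facts determine $n$. For a gap, choose $Z$ disjoint from the lifts of the path.
\end{proof}

\begin{corollary}\label{cor:small}
If $M$ has a gap, then $|S|\geq4$. If in addition $p$ is even, then $|S|\geq8$.
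\end{corollary}

\begin{proof}
Up to $\iota$, the $p$ edges of the strip on $\{x=0\}$ cover the interval $0<\theta_\mu<1$ once. The signature jumps at a zero of $\Delta_M$ by at most twice its multiplicity, so the total variation of $n$ around $\cA$ is at most $2g$. Since $n$ vanishes somewhere, $|n|\leq g$. Hence $|S|\geq4a/g\geq4$. If $p$ is even, then $\Delta_M(-1)=\pm1$ by \eqref{eq:torsion}. The Conway polynomial gives $\Delta_M(-1)\equiv1-4a\pmod{16}$, so $a$ is even. Thus $a\geq2g$ and $|S|\geq8$.
\end{proof}

\subsection{Fillings of odd order}\label{ssec:odd}

In this subsection $p$ is odd and $M$ has a gap. Halves of elements of $\Z/p\Z$ are taken in $\Z/p\Z$. For a function $f$ on $\Z/p\Z$ and a $p$th root of unity $z\neq1$, put
\[ \hat f=\sum_jf(j)z^{2j},\qquad t=z^2,\qquad \{k\}=z^k-z^{-k},\qquad \br k=z^k+z^{-k}. \]
By symmetry, \eqref{eq:torsion} becomes $\Delta_M\{c\}\{d\}=\pm\{1\}\{b\}$. The sign is $+$, as we see by dividing by $\{1\}\{c\}$ and reducing modulo $(p,z-1)$.

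Let $A(j)$ and $A_0(j)$ be the exponents of $\Delta_M\cdot[p]$ and of $[p]$ that are congruent to $j$. Both functions are odd. Applying $t\frac{d}{dt}$ to $(t^{1/2}-t^{-1/2})\,\Delta_M\cdot[p]=(t^{p/2}-t^{-p/2})\Delta_M$ gives
\begin{equation}\label{eq:Ahat}
\hat A=\frac{p\,\Delta_M}{\{1\}}=\frac{p\{b\}}{\{c\}\{d\}},\qquad \hat A_0=\frac p{\{1\}}.
\end{equation}
Define averages over the four choices of signs by
\[ \bar A(s)=\tfrac14\sum A\big(s\pm\tfrac c2\pm\tfrac d2\big),\qquad \bar A_0(s)=\tfrac14\sum A_0\big(s\pm\tfrac12\pm\tfrac b2\big). \]

Choose a peripheral class $\kappa$ with $p\kappa=\lambda+b'\lambda'$. It represents $\pm[K]$, and $b'\equiv\pm b$, with signs fixed by the orientation conventions. Label each vertex of $\bar\T$ by $p\theta_\kappa\in\Z/p\Z$. A step to the right adds $1$ to the label, and a step up adds $b'$. Label each edge and each square by the average of the labels of its vertices. Then $n$ becomes a function on $\Z/p\Z$, and the vertical edge $s$ separates the squares $s\pm\frac12$.

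\begin{lemma}\label{lem:formula}
We have $n(s+\frac12)-n(s-\frac12)=\frac2p\big(\bar A(s)-\bar A_0(s)\big)$. Equivalently,
\begin{equation}\label{eq:nhat}
\{1\}^2\,\hat n=\br{b+1}-\Delta_M\br{c+d}.
\end{equation}
\end{lemma}

\begin{proof}
The vertex $j$ gives characters of $\pi_1(L)$ and $\pi_1(L_0)$ that send $\kappa$ to $\omega^j$. By the Casson--Gordon surgery formula (\cite[\S3]{cg}; see \cite[\S2]{bl} for surgery on homology spheres), the signature $\sigma(j)$ at this vertex is the difference of their rho invariants, up to a universal sign. The formula for rho invariants of lens spaces \cite[\S2]{aps} then gives
\[ \hat\sigma=\pm\left(\frac{\br c\br d}{\{c\}\{d\}}-\frac{\br1\br b}{\{1\}\{b\}}\right). \]
By Lemma~\ref{lem:n}, the jump of $n$ at $s$ is $\pm\frac12\big(\sigma(s+\frac b2)-\sigma(s-\frac b2)\big)$, whose transform is $\mp\frac12\{b\}\hat\sigma$. Comparing with \eqref{eq:Ahat} proves the first formula up to a universal sign.

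To find the sign, take the $7$-surgery on the right-handed trefoil, where $(c,d)=(2,3)$ up to signs and $a=1$. The right side of the formula equals $1$ at $s=-2$, equals $-1$ at $s=2$, and vanishes elsewhere. With the opposite sign we would have $\sum n\equiv-4\pmod7$, whereas $\sum n=4$.

The transform of the first formula is $2\{1\}^2\hat n=\br1\br b-\Delta_M\br c\br d$. Adding $0=\{1\}\{b\}-\Delta_M\{c\}\{d\}$ gives \eqref{eq:nhat}.
\end{proof}

The formulas above remain valid if we negate $b$ together with $c$ or with $d$. So we may assume that $0<c,d<p/2$. In fact $c,d\geq2$, since otherwise $A=A_0$ and $\Delta_M=1$.

By \eqref{eq:Ahat}, the transform of $A(j+\frac c2)-A(j-\frac c2)$ is $-p\{cd\}/\{d\}$, which is $-p$ times a sum of $c$ distinct powers of $t$. This function has mean zero, so
\begin{equation}\label{eq:steps}
A(j+c)-A(j)=c-p\ \text{ for exactly $c$ values of $j$, and equals $c$ otherwise.}
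\end{equation}
The same holds for $d$.

\begin{lemma}\label{lem:lower}
Unless $\gcd(c,d)=1$ and $cd<p$, we have $24a\geq\frac34p^2+1-c^2-d^2$.
\end{lemma}

\begin{proof}
By \eqref{eq:steps}, $(1-t^c)\sum_jt^{A(j)}$ is $1-t^p$ times a sum of $c$ monomials. So $\Delta_M\cdot[c]$ has nonnegative coefficients. Hence $\Delta_M\cdot[c][d]$ is a sum of $cd$ monomials, possibly repeated. Let $V$ be $12$ times the mean square of their exponents. Then $V=24a+c^2+d^2-2$, and we must show that $V\geq\frac34p^2-1$.

The polynomial $\Delta_M\cdot[c][d]$ agrees with $[cd]$ whenever $z^p=1$. Suppose first that $cd=kp+e$ with $k\geq1$ and $0<e<p$. The exponents can then be divided into $k$ sets of $p$ distinct numbers and one set of $e$ distinct numbers. Any $j$ distinct numbers with integer differences have sum of squares at least $j(j^2-1)/12$. Therefore
\[ V+1\geq\frac{kp^3+e^3}{kp+e}\geq\frac{p^3+e^3}{p+e}=p^2-pe+e^2\geq\tfrac34p^2. \]

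Now suppose that $cd<p$ and $h=\gcd(c,d)>1$. Since $\Delta_M\cdot[c]=\{cd\}/\{d\}$ whenever $z^p=1$, its exponents have the form $id+p\epsilon_i$, where $i$ runs over the exponents of $[c]$. The $\epsilon_i$ lie either all in $\Z$ or all in $\frac12+\Z$. The exponents of $\Delta_M\cdot[c][d]$ are then $w+p\epsilon_i$, where $w$ runs over the exponents of $[cd]$ and each $i$ occurs $d$ times. Note that $|w|<p/2$, and that the mean of $|w|$ is less than $p/4$.

If $\epsilon_i\in\frac12+\Z$, the exponents have mean absolute value greater than $p/4$, so $V>\frac34p^2$. If $\epsilon_i\in\Z$, we use the fact that the exponents of $\Delta_M\cdot[c]$ are distinct modulo $c$. Those with $\epsilon_i=0$ are congruent to each other modulo $h$, so there are at most $c/2$ of them. Thus at least half of the numbers $w+p\epsilon_i$ exceed $p/2$ in absolute value, and $V>\frac32p^2$.
\end{proof}

\begin{proposition}\label{prop:half}
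If $|S|<p/2$, then $\gcd(c,d)=1$ and $cd<p$.
\end{proposition}

\begin{proof}
Note that $p\geq9$, by Corollary~\ref{cor:small}. We use the $\ell^2$ inner product on functions on $\Z/p\Z$. Divide $S$ into maximal runs of consecutive squares. A run of length $\ell$ has $\ell+1$ vertical edges, and different runs share no edges. Define $W$ to take the values $\frac\ell2,\frac\ell2-1,\dots,-\frac\ell2$ on these edges, from left to right, and to vanish on all other edges. Since $\sum\ell\leq\frac{p-1}2$, we have
\[ 96\|W\|^2=8\sum\ell(\ell+1)(\ell+2)\leq(p^2-1)(p+3)<p(p^2+3p). \]
Summation by parts and Lemmas~\ref{lem:n} and \ref{lem:formula} give
\[ 4a=\sum_s\big(n(s+\tfrac12)-n(s-\tfrac12)\big)W(s)=\tfrac2p\big(\bar A\cdot W-\bar A_0\cdot W\big). \]
We have $\bar A\cdot W\leq\frac14\|\bar A\|^2+\|W\|^2$. Also $\bar A_0(s+1)\leq\bar A_0(s)+1$, so along each run $\bar A_0+W$ is nonincreasing. The function $W$ is decreasing there and has sum zero, so $(\bar A_0+W)\cdot W\geq0$. In other words $-\bar A_0\cdot W\leq\|W\|^2$. Therefore
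\begin{equation}\label{eq:upper}
96a<\tfrac{12}p\|\bar A\|^2+p^2+3p.
\end{equation}

We next compute $\|\bar A\|^2$. We have $\frac{12}p\|A\|^2=24a+p^2-1$. By \eqref{eq:steps}, the differences of $A$ with steps $c$ and $d$ have squared norms $pc(p-c)$ and $pd(p-d)$. The mixed second difference has transform $p\{b\}$, so its squared norm is $2p^2$. Parseval's identity and $|\br k|^2=4-|\{k\}|^2$ now give
\[ \tfrac{12}p\|\bar A\|^2=24a+p^2-1-3c(p-c)-3d(p-d)+\tfrac32p. \]
Substituting into \eqref{eq:upper}, we get
\[ 72a+3c(p-c)+3d(p-d)<2p^2+\tfrac92p-1. \]
If the proposition failed, then by Lemma~\ref{lem:lower} the left side would be at least
\[ \tfrac94p^2+3+3c(p-2c)+3d(p-2d)\geq\tfrac94p^2+3p. \]
This forces $p<6$, a contradiction.
\end{proof}

We now treat the remaining case. In the next lemma we allow $d>p/2$.

\begin{lemma}\label{lem:torus}
Suppose that, up to signs and order, the parameters are represented by coprime integers $2\leq c<d$ such that $p$ lies in the semigroup $\Sigma$ generated by $c$ and $d$. Then $2g=(c-1)(d-1)$ and $|S|=\min(p,cd-2)$. If $4g-1\leq p$, then $M$ is Seifert fibered over $D^2(c,d)$.
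\end{lemma}

\begin{proof}
The Alexander polynomial of $T_{c,d}$ is a shift of $(1-t)\sum_{j\in\Sigma}t^j$. Its product with $[p]$ has nonnegative coefficients because $\Sigma+p\subset\Sigma$, and it agrees with $\Delta_M$ at the $p$th roots of unity. These values determine $A$ by \eqref{eq:Ahat}, so the two polynomials are equal. This gives the genus.

Let $r(j)$ be the number of elements of $\Sigma$ that are at most $j$. As Laurent polynomials in $z$,
\[ \frac{\br{cd+1}-\Delta_M\br{c+d}}{\{1\}^2}=\sum_{j=0}^{cd-1}n_jz^{2j+1-cd},\qquad n_j=j+1-r(j)-r(j-c-d). \]
We have $n_j=n_{cd-1-j}$ and $n_0=0$. The value at $z=1$ is $(c^2-1)(d^2-1)/6=4a$. So by \eqref{eq:nhat} and Lemma~\ref{lem:n}, $n$ is obtained by adding up the $n_j$ over residue classes modulo $p$.

To compute $|S|$, it remains to show that $n_j>0$ for $1\leq j<cd/2$. That is, we must show that $[0,j]$ contains more than $r(j-c-d)$ integers outside $\Sigma$. If $j<d$, the integer $1$ suffices. Otherwise put $e=\big|\lfloor d/2\rfloor c-\lfloor c/2\rfloor d\big|\leq d/2$. An element $uc+vd\leq j-d$ with $u,v\geq0$ has $u<\lfloor d/2\rfloor$ and $v<\lfloor c/2\rfloor$. Adding $e$ to it gives $u'c+v'd\leq j$, where either $0\leq u'<d$ and $v'<0$, or $0\leq v'<c$ and $u'<0$. Such a number is not in $\Sigma$. So there are at least $r(j-d)>r(j-c-d)$ integers of the required kind.

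For the last claim, the class $[K]$ is $d$ times one core of the Heegaard splitting of $L$ and $c$ times the other, for suitable orientations. So $K$ is homologous to a knot $K'$ on the Heegaard torus with winding numbers $d$ and $c$. The exterior of $K'$ is Seifert fibered over $D^2(c,d)$ and has genus $g$. A knot that generates $H_1(L)$ and has genus at most $(p+1)/4$ is the unique simple knot in its homology class. This is Baker's theorem \cite{baker}, combined with \cite[Proposition~3.3]{hedden} and \cite[Theorem~3 and the discussion after it]{rasmussen}. Hence $K$ is isotopic to $K'$.
\end{proof}

\begin{corollary}\label{cor:seifert}
The manifold $M$ is Seifert fibered over a disk with two singular fibers if either
\begin{enumerate}
\item $|S|<p/2$, or
\item $p\in\{7,11\}$ and two vertically adjacent squares of $\bar\T$ are gaps.
\end{enumerate}
\end{corollary}

\begin{proof}
In case (1), Proposition~\ref{prop:half} shows that Lemma~\ref{lem:torus} applies, since $\Sigma$ contains every integer greater than $cd$. Then $4g\leq2(cd-4)<2|S|<p$.

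In case (2) we list the pairs $2\leq c\leq d<p/2$. Replace $(c,c)$ by $(c,p-c)$, and for $p=11$ replace $(2,4)$ by $(2,7)$. Then Lemma~\ref{lem:torus} applies to every pair except $(4,5)$ with $p=11$. Two gaps force $cd\leq p$. This leaves $(2,3)$, and also $(2,5)$ when $p=11$, and for these $4g-1\leq p$.

For $(4,5)$ and $p=11$, equation~\eqref{eq:Ahat} gives $\Delta_M=t^2-1+t^{-2}$, so $a=4$. Then \eqref{eq:nhat} reads $\{1\}^2\hat n=\br1-\br5$. Thus $n$ is $0$ at $\pm\frac12$, is $1$ at $\pm\frac32$, and is $2$ elsewhere. The labels of its two zeros differ by $1$, whereas those of vertically adjacent squares differ by $\pm b\equiv\pm2$.
\end{proof}

\section{Essential rational longitudes}\label{sec:essential}

\begin{proposition}\label{prop:essential}
Let $Y$ be minimal and $\SL(2,\C)$-reducible, with $|H_1(Y)|$ odd or less than $16$. Write $Y=M_1\cup M_2$ as in Lemma~\ref{lem:minimal}. Then $o_1=o_2=1$.
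\end{proposition}

\begin{proof}[Proof for odd order]
Here $H_1(M_1)\cong\Z$, so $o_1=1$. Suppose that $o=o_2\geq3$. It suffices to find an irreducible $\PSL(2,\C)$ representation of $\pi_1(M_1)$ that kills $\lambda_2^o$ and whose peripheral values are diagonalizable. Indeed, it lifts to $\SL(2,\C)$. Since $o$ and $p$ are odd, we can twist the lift so that it kills $\lambda_2^o$. It then extends over $M_2$ by an abelian representation.

If $M_1$ is Seifert fibered, its base is a disk with at least two cone points, of coprime orders $c$ and $d$. Then $\pi_1(M_1)$ surjects onto the $(c,d,o)$ triangle group, with the peripheral subgroup mapping to $\Z/o\Z$. This triangle group is not Euclidean, and we use its geometric representation.

If $M_1$ is hyperbolic, let $O$ be the orbifold $M_1(\lambda_2)$ with cone angle $2\pi/o$ along the core. Surfaces meet the core an even number of times, and $o\geq3$. So a closed 2-suborbifold of nonnegative Euler characteristic meets $M_1$ in a sphere, a torus, or an annulus. Hence $O$ is irreducible and atoroidal, and so it is geometric \cite{blp}. It is not Seifert fibered, because its singular locus would be a fiber and $M_1$ would be Seifert fibered.

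If $O$ is hyperbolic, we use its holonomy, under which $\lambda_2$ is a nontrivial elliptic element. If $O$ is Euclidean, we use the rotational part of the holonomy, which is noncyclic because $H_1(O)$ is finite. If $O$ is spherical, we use one of the projections $\SO(4)\to\SO(3)$. Its image is noncyclic, since otherwise $\pi_1(O)$ would preserve a Hopf fibration.
\end{proof}

\begin{proof}[Proof for even order]
If the claim fails, then by \eqref{eq:order} we may assume that $(o_1,o_2)=(1,2)$. There is a degree-1 map from $M_2$ onto the twisted $I$-bundle $N$ over the Klein bottle that is a homeomorphism on the boundary and preserves rational longitudes \cite[Proposition~4.5]{gsz1}. So $M_1\cup N$ is $\SL(2,\C)$-reducible, and $|T_1|\,p\leq3$.

Write $\pi_1(N)=\langle u,v\mid uvu^{-1}=v^{-1}\rangle$, with $\lambda_2=v$ and with fiber $\phi=u^2$. By \cite[Lemma~4.1]{gsz2}, the set $R(N)$ is the union of the horizontal lines and $\{\theta_\phi=1\}$, and its points off the horizontal lines come from irreducible representations. Write $\lambda_1=\pm p\phi+k\lambda_2$. If $|k|\geq2$, then $\{\theta_\phi=1\}$ meets $\{x=0\}$ off the horizontal lines, which is impossible. So $|k|\leq1$.

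A representation of $\pi_1(M_1(\lambda_2))$ with diagonalizable values extends over $N$, by sending $u$ to a square root of the image of $\phi$. Hence $M_1(\lambda_2)$ is almost reducible, and it is a lens space by Corollary~\ref{cor:three}. Lemma~\ref{lem:path} now gives a path $\eta\subset R_1$. If $k=0$, then $\eta$ meets $\{x=1\}=\{\theta_\phi=1\}$, a contradiction. So $k=\pm1$. Then $\tau$ adds $1$ to $\theta_\phi$, and so no irreducible representation of $\pi_1(M_1)$ has $\theta_\phi\in\Z$.

Suppose that $T_1=0$. The lines $\theta_\phi\in\Z$ meet the strip $\{0<y<1\}$ in the diagonals of two squares that are exchanged by $\tau'$. These diagonals miss $\Gamma$, so $M_1$ has a gap. Since $p\leq3$, this contradicts Corollary~\ref{cor:small}.

Otherwise $p=1$ and $x=\pm\theta_\phi\pm y$. Along $\eta$ the coordinate $x$ changes by $2$, while $\theta_\phi$ and $y$ each change by at most $1$. So the endpoints of $\eta$ are central. Over such a point there is a limit of irreducible representations of $\pi_1(M_1)$. It is not central, and after twisting it sends $\phi$ to $-1$. There is a non-central representation of $\pi_1(N)$ with the same boundary values, which sends $u$ to an element of order four and $v$ to $\pm1$. Conjugating it suitably gives a non-abelian $\SU(2)$ representation of $\pi_1(M_1\cup N)$, a contradiction.
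\end{proof}

\section{Gluing along nullhomologous longitudes}\label{sec:gluing}

The remaining case is the following theorem, which extends \cite[Theorem~5.1]{gsz2}.

\begin{theorem}\label{thm:gluing}
Let $Y=M_1\cup M_2$ be $\SL(2,\C)$-reducible, with $o_1=o_2=1$ and $T_1=0$, and with $M_1(\lambda_2)$ and $M_2(\lambda_1)$ standard. Then:
\begin{enumerate}
\item $p\geq7$, and $(|T_2|,p)$ is not $(2,7)$, $(3,7)$, or $(3,11)$;
\item if $T_2=0$ and $p$ is even, then $p\geq16$;
\item if $T_2=0$ and $p$ is odd, then $Y$ is a Motegi manifold.
\end{enumerate}
\end{theorem}

We first show how this implies the results of the introduction.

\begin{proof}[Proof of Theorems~\ref{thm:16}, \ref{thm:35}, and \ref{thm:primes}]
The existence claims follow from Example~\ref{ex:sharp}. For the rest, let $Y$ be $\SL(2,\C)$-reducible and not standard. Passing to the target of a degree-1 map, we may assume that $Y$ is minimal. This replaces $H_1(Y)$ by a direct summand. By Lemma~\ref{lem:minimal} and Propositions~\ref{prop:essential} and \ref{prop:grid}, we have $Y=M_1\cup M_2$ with $o_1=o_2=1$, with standard fillings, and with $p\geq4$.

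Suppose that $|H_1(Y)|=|T_1||T_2|\,p<16$. Then we may assume that $T_1=0$. Part (1) of Theorem~\ref{thm:gluing} gives $T_2=0$, and parts (2) and (3) give a contradiction.

Suppose instead that $|H_1(Y)|$ is odd. Then $T_1=0$, and the filling $M_2(\lambda_1)$ is a lens space with homology $T_2\oplus\Z/p\Z$. So $|T_2|$ is coprime to $p$. If $|H_1(Y)|$ is a prime power, this forces $T_2=0$. If $|H_1(Y)|<35$ and $T_2\neq0$, then $p\geq7$ forces $|T_2|=3$ and $p\in\{7,11\}$, which part (1) excludes. So in both cases $T_2=0$, and $Y$ is a Motegi manifold. Its order is at least $35$, which proves Theorem~\ref{thm:35}. A cyclic group of prime power order has no nonzero proper direct summand, which proves Theorem~\ref{thm:primes}.
\end{proof}

\subsection{The case of a Seifert fibered piece}

\begin{lemma}\label{lem:seifert-side}
In the situation of Theorem~\ref{thm:gluing}, suppose that $p$ is odd, that $|T_2|\leq3$, and that $M_1$ is Seifert fibered over $D^2(c,d)$. Then $p\geq6|T_2|-1$. If $T_2=0$, then $Y$ is a Motegi manifold.
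\end{lemma}

\begin{proof}
Let $\phi$ be the fiber slope of $M_1$. Then $\Delta(\phi,\lambda_1)=cd\geq6$, and $\Delta(\phi,\lambda_2)=1$ because $M_1(\lambda_2)$ is a lens space. The group $\pi_1(M_1)/\langle\phi\rangle$ is the free product of cyclic groups of orders $c$ and $d$, and $\lambda_2^{\pm1}$ maps to the product of their generators. Send these generators to
\[ \begin{pmatrix}\zeta&1\\0&\zeta^{-1}\end{pmatrix},\qquad \begin{pmatrix}\zeta'&0\\u&\zeta'^{-1}\end{pmatrix}, \]
where $\zeta=e^{\pi i/c}$ and $\zeta'=e^{\pi i/d}$. As $u$ varies, their product runs through every nontrivial conjugacy class of $\PSL(2,\C)$. So every $\SL(2,\C)$ representation of $\pi_1(M_2(\phi))$ agrees on the torus, up to signs, with one of $\pi_1(M_1)$. Since $p$ is odd, we can correct the signs by twisting the two sides. Hence $M_2(\phi)$ is $\SL(2,\C)$-reducible. Its homology has order $|T_2|\leq3$, so it is $S^3$, $\RP^3$, or $\pm L(3,1)$. In particular $M_2$ contains no Klein bottle.

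The filling $M_2(\lambda_1)$ is a lens space or is reducible, and $\Delta(\phi,\lambda_1)>1$. In the first case $M_2$ is Seifert fibered by the cyclic surgery theorem \cite{cgls}. In the second case it is Seifert fibered or a cable on $N$ \cite[Theorem~1.2]{bz}, and a cable on $N$ contains a Klein bottle. So $M_2$ is Seifert fibered. Its lens space filling shows that the base is some $D^2(c',d')$ and that the fiber slope $\phi'$ has $\Delta(\phi,\phi')=1$. Then $\lambda_1\neq\phi'$, and since $M_2(\lambda_1)$ is standard we must have $\Delta(\lambda_1,\phi')=1$.

We have $|T_2|=\gcd(c',d')$, and $e=\Delta(\lambda_2,\phi')=c'd'/|T_2|$ is at least $|T_2|$. In the basis $\phi,\phi'$ we have $\lambda_1=\pm\phi\pm cd\,\phi'$ and $\lambda_2=\pm e\phi\pm\phi'$. Hence $p=cde\pm1\geq6|T_2|-1$.

If $T_2=0$, then $M_2(\phi)=S^3$. Also $M_1(\phi')$ is a lens space of order $\Delta(\lambda_1,\phi')=1$. So both pieces are torus knot exteriors, and the meridian of each is the fiber of the other.
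\end{proof}

\subsection{Proof of Theorem~\ref{thm:gluing}}

By Proposition~\ref{prop:grid}, we have $p\geq4$ and $M_1$ is as in Setup~\ref{setup}. We write $\Gamma_1$, $n_1$, and $S_1$ for the objects attached to it. The same proposition gives a path in $R_2$ that crosses a block from bottom to top, and whose interior lies in a single column of squares and misses $R_1$. The same is true of its translates by $\tau$ and $\tau'$. Since $\Gamma_1$ avoids a neighborhood of the horizontal lines, we can move the endpoints of this path off the vertical lines. So $M_1$ has a gap, and for odd $p$ it has two vertically adjacent gaps.

Corollary~\ref{cor:small} now excludes $p=4,5,6$. If $p\in\{7,11\}$, then $M_1$ is Seifert fibered by Corollary~\ref{cor:seifert}, and Lemma~\ref{lem:seifert-side} excludes the three listed pairs. This proves (1).

Now let $T_2=0$. Then $M_2$ is also as in Setup~\ref{setup}, and it has a gap. We claim that
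\[ |S_1|+|S_2|\leq p. \]
The set $\Gamma_1$ misses the horizontal lines and $\Gamma_2$ misses the vertical lines. A common point would therefore come from irreducible representations on both sides, so $\Gamma_1\cap\Gamma_2=\emptyset$. If $n_1(Q)\neq0$, then some lift of $Q$ contains a compact connected subset of $\Gamma_1$ that joins its left and right sides. Indeed, otherwise each lift would contain a path from bottom to top avoiding $\Gamma_1$, and we could choose $Z$ disjoint from both paths. The corresponding statement holds for $n_2$, with the top and bottom sides. Two connected sets that cross a square in these two ways must meet.

If $p$ is odd, any two lifts to $\T$ of a square of $\bar\T$ differ by an element of $\langle\tau,\tau'\rangle$. Since $\tau$ preserves $\Gamma_1$ and $\tau'$ preserves $\Gamma_2$, the sets $S_1$ and $S_2$ are disjoint. If $p$ is even, then $n_1$ takes the same value on the two squares in the lower half of a block, and $n_2$ takes the same value on the two squares in the left half. There are $p/2$ blocks modulo $\tau=\tau'$, which preserves both $\Gamma_i$. No block contributes to both $S_1$ and $S_2$, since otherwise both $\Gamma_i$ would cross its lower left square. This proves the claim.

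If $p$ is even, Corollary~\ref{cor:small} gives $p\geq16$, which is (2). If $p$ is odd, then after relabeling we have $|S_1|<p/2$. So $M_1$ is Seifert fibered by Corollary~\ref{cor:seifert}, and Lemma~\ref{lem:seifert-side} gives (3). \qed

\end{document}
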